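# Linear systems with outlying singular values, and the whole singular value spectrum, in input-sparsity time

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $A$ have $N$ nonzero entries, in any pattern. If all but the $k$ largest singular values of $A$ lie within a factor $\kappa$ of each other, we solve $Ax=b$ in $\tilde O(N\kappa+k^3)$ operations. For $\kappa=\tilde O(1)$ we need $\tilde O(N+k^\omega)$ operations, for every matrix multiplication exponent $\omega>9/4$.

With no assumption on $A$, we also approximate the vector of all singular values to relative $\ell_1$ error $\varepsilon$ in $\tilde O(N\,\mathrm{poly}(1/\varepsilon))$ operations. The same bound holds for the nuclear norm and for every Schatten $p$-norm with $p>1/2$. For general matrices, nearly linear time was previously known for these problems only on dense inputs.

## 1. Introduction

Dereziński and Rebrova [DR] showed that the convergence rate of sketch-and-project is governed by a low-rank approximation error, so a few large singular values do not slow it down. Later work asked what this means for running time: can large singular values be handled at essentially no cost beyond reading the input? Dereziński and Sidford [DS] settled this for dense matrices. We treat sparse matrices.

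Write $N=\mathrm{nnz}(A)$, and let $\sigma_1\ge\sigma_2\ge\cdots$ be the singular values of $A$. Let $\omega$ be any exponent such that $k\times k$ matrices can be multiplied in $O(k^\omega)$ operations. The current record allows every $\omega>9/4$ [OAI].

### Previous results

**Linear systems.** Let $A$ be $n\times n$ with $\sigma_{k+1}/\sigma_n\le\kappa$.

| Method | Operations |
|---|---|
| Conjugate gradient [AL] | $\tilde O(N(k+\kappa))$ |
| Sketch-and-project [DY], for $\kappa=O(1)$ | $\tilde O(n^2+nk^{\omega-1})$ |
| Sketched preconditioning [DMY], for $\kappa=O(1)$ | $\tilde O(n^{2.065}+k^\omega)$ |
| Recursive preconditioning [DS] | $\tilde O(n^2\kappa+k^\omega)$ |

Algorithms that use only matrix-vector products need $\Omega(k)$ of them (see [A+, §2.4]). Problem 2.5 of the Simons workshop list [A+] asks whether $\tilde O(N\kappa+k^\omega)$ operations suffice.

**The spectrum.** For a $(1+\varepsilon)$-approximation of the nuclear norm, with $\varepsilon$ fixed, Musco, Netrapalli, Sidford, Ubaru and Woodruff [MNSUW] need $\tilde O(N\sqrt n+n^2)$ operations. If the rows are uniformly sparse, they need $\tilde O(Nn^{1/3}+n\sqrt N)$. The bound of [DS] is $\tilde O(N+n^2)$, and it covers Schatten $p$-norms for $1/2<p<2$. Time $\tilde O(N)$ was known for even integers $p$, and for $p\ge2$ under uniform row sparsity [MNSUW].

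### New results

We count exact arithmetic operations, as in [A+] and [DMY].

**Theorem A (linear systems).** Fix $\delta\in(0,1/4]$. Let $A\in\mathbb R^{m\times n}$ have full column rank. Suppose we are given $1\le k<n$ and bounds $\sigma_+\ge\sigma_{k+1}$ and $0<\sigma_-\le\sigma_n$. Put $\kappa=\sigma_+/\sigma_-$, and let $x^*$ minimize $\|Ax-b\|$. With high probability we can compute $x$ with $\|A(x-x^*)\|\le\varepsilon\|Ax^*\|$ in
$$\tilde O\Big(N\kappa+k^\omega+k^{9/4+\delta}\min(\kappa,k)^{3/4-\delta}\Big)$$
operations. Here $\tilde O$ hides powers of $\log(N\sigma_1/(\varepsilon\sigma_n))$. If $A$ is positive definite, $\kappa$ may be replaced by $\sqrt\kappa$.

So the answer to Problem 2.5 is yes in the following cases.

* With classical multiplication it is yes for all $N$, $k$ and $\kappa$: the cost is $\tilde O(N\kappa+k^3)$.
* For every $\omega>9/4$ it is yes when $\kappa=\tilde O(1)$, the setting of [DY] and [DMY]: the cost is $\tilde O(N+k^\omega)$.
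* For every $\omega>9/4$ it is yes for all $\kappa$ when $N\ge k^\omega$.

For example, take $N=O(n)$, $k=n^{1/3}$ and $\kappa=O(1)$. The conjugate gradient bound is $n^{4/3}$, the bound of [DS] is $n^2$, and ours is $\tilde O(n)$. Section 6 describes the range that remains open.

**Theorem B (the spectrum).** Fix $p>1/2$. For any real matrix $A$ and any $\varepsilon\in(0,1)$, with high probability we can compute $\tilde\sigma_1\ge\tilde\sigma_2\ge\cdots\ge0$ with
$$\tilde\sigma_i\le\sigma_i\ \text{ for all } i,\qquad \sum_i(\sigma_i^p-\tilde\sigma_i^p)\le\varepsilon\sum_i\sigma_i^p ,$$
in $N\varepsilon^{-7}\,\mathrm{polylog}(N/\varepsilon)$ operations.

Theorem B has no dependence on a condition number and does not use fast matrix multiplication. It follows from a structural result. Let $n_A(s)$ be the number of singular values of $A$ larger than $s$.

**Theorem C (pruning).** Fix $p>1/2$. Let $K\ge1$ and $\varepsilon\in(0,1)$, and suppose $n_A(s)\le Ks^{-p}$ for all $s\ge1$. With probability at least $0.9$, in $\tilde O(N\varepsilon^{-2})$ operations we can find

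* a matrix $A'$ obtained from $A$ by deleting at most $\varepsilon K$ rows and columns in total, and
* a procedure that applies a factor-2 spectral approximation of $(I+A'^\top A')^{-1}$ in $\tilde O(N\varepsilon^{-2})$ operations.

Here $\tilde O$ hides powers of $\log(NK/\varepsilon)$.

### Method

As in [DS], we precondition through a chain of smaller and smaller matrices, and we switch between rows and columns with the Woodbury identity. The sketches of [DS] reduce dimensions, but they need not reduce the number of nonzeros. We use sampled submatrices, which do.

For Theorem C we show that, after a few deletions, uniform sampling of both rows and columns gives a good chain. Sampling at rate $\rho$ leaves about $\rho^2N$ nonzeros for every sparsity pattern.

In Theorem A nothing may be deleted, so $\tilde O(k)$ heavy rows and columns stay in every matrix of the chain. To limit how often they are visited, we stop the chain early and solve its last matrix by a separate argument.

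## 2. Tools

We discard the zero rows and columns of $A$, so both dimensions are at most $N$. Each section fixes a logarithmic integer parameter $\Lambda$, larger than a suitable constant, with $2^\Lambda\ge N$. We build solvers only for matrices whose norm and dimensions are $2^{O(\Lambda)}$.

The notation $\tilde O$ hides $\Lambda^{O(1)}$, where the exponent may depend on $p$ or $\delta$. "With high probability" (whp) means with probability at least $1-2^{-c\Lambda}$, for any desired constant $c$.

Write $X\approx_cY$ for $c^{-1}Y\preceq X\preceq cY$. For a matrix $B$, put
$$M_B=I+B^\top B,\qquad d(B)=\operatorname{tr}(B^\top B\,M_B^{-1}).$$
The quantity $d(B)=d(B^\top)$ is a monotone concave function of $B^\top B$. For $c\ge 1$,
$$\|B-\tilde B\|\le c\quad\Longrightarrow\quad M_B\approx_{1+2c^2}M_{\tilde B}.\tag{1}$$
Let $|B|$ be the cost of multiplying a vector by $B$ or $B^\top$, including reading the input and writing the output.

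We use four standard facts.

**(F1) Matrix Chernoff bound [Tr].** There is $\gamma=O(\Lambda)$ with the following property. Let $X_i\succeq0$ be independent, with $M=\mathbb E\sum X_i\succ0$. If $X_i\preceq M/\gamma$ for every non-deterministic $X_i$, then $\sum X_i\approx_2M$ whp. (Deterministic summands can be split into small pieces.)

**(F2) Johnson–Lindenstrauss lemma.** Multiplying a matrix by $O(\Lambda/\eta^2)$ random sign vectors gives all its squared row norms to within a factor $1\pm\eta$, whp.

**(F3) Sparse embeddings [NN, Co].** For every $r$ there is a random matrix $\Omega$ with $\tilde O(r)$ rows, whose columns are unit vectors with $\tilde O(1)$ nonzeros, such that the following holds. For any fixed subspace of dimension at most $r$, whp $\frac12\|x\|^2\le\|\Omega x\|^2\le2\|x\|^2$ on that subspace.

**(F4) Chebyshev iteration.** Let $Z,M\succ0$, with the spectrum of $ZM$ in a known interval $[a,b]$, $a>0$. There is an explicit polynomial $q$ of degree $O(\sqrt{b/a}\,\log(2/\eta))$ with $(1-\eta)M^{-1}\preceq q(ZM)Z\preceq(1+\eta)M^{-1}$.

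A **solver for $B$ of cost $T$** is a procedure that applies a fixed symmetric matrix $Z\approx_2M_B^{-1}$ in at most $T$ operations.

**Lemma 1.** Suppose $B$ has a solver of cost $T$.

* (a) For $\eta=2^{-O(\Lambda)}$, we can apply a symmetric $Z$ with $(1-\eta)M_B^{-1}\preceq Z\preceq M_B^{-1}$ at cost $O(\Lambda(T+|B|))$.
* (b) $B^\top$ has a solver of cost $O(\Lambda(T+|B|))$.
* (c) If $aM_B\preceq M_{B'}\preceq bM_B$ with $a,b$ known, then $B'$ has a solver of cost $O(\sqrt{b/a}\,(T+|B'|))$.

*Proof.* Parts (a) and (c) follow from (F4). For (b), use $M_{B^\top}^{-1}=I-BM_B^{-1}B^\top$. Replacing $M_B^{-1}$ by the matrix $Z$ of (a) changes the right side by at most $\eta$ in norm. Take $\eta=1/(2+2\|B\|^2)$ or smaller. ∎

## 3. Proof of Theorem C

In this section $\Lambda=\Theta(\log(NK/\varepsilon))$.

Let $F$ and $B$ have the same number of columns, and let $f_i^\top$ be the rows of $F$. We say that $B$ **$(\beta,\rho)$-dominates** a set $G$ of rows of $F$ if
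$$f_if_i^\top\preceq\beta M_B\ \ (i\in G),\qquad \rho\sum_{i\in G}f_if_i^\top\preceq\beta M_B .$$

### 3.1 A uniform sample dominates most rows

The first half of the next proof is a leave-one-out argument of the kind used in [CLMMPS] and [DR].

**Lemma 2.** Let $X$ contain each row of a fixed matrix $F$ independently with probability $\rho$, and let $F[X]$ be the sampled matrix. There is a random set $D$ with
$$\mathbb E|D|\le\frac4\rho\,\mathbb E\,d(F[X])$$
such that whp $F[X]$ $(O(\Lambda),\rho)$-dominates the rows outside $D$.

*Proof.* Write $X=X'\cup X''$, where $X'$ and $X''$ are independent samples of rate $\rho'=1-\sqrt{1-\rho}\ge\rho/2$. Put $M'=M_{F[X']}$ and $D=\{i:f_i^\top M'^{-1}f_i>1\}$.

Let $g_i=f_i^\top M_{F[X'\setminus\{i\}]}^{-1}f_i$. Then $g_i$ is independent of the event $i\in X'$, and $g_i>1$ for $i\in D$. By the Sherman–Morrison formula, $d(F[X'])=\sum_{i\in X'}g_i/(1+g_i)$. Hence
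$$\mathbb E\,d(F[X])\ge\rho'\sum_i\mathbb E\frac{g_i}{1+g_i}\ge\frac\rho4\,\mathbb E|D|.$$

For $i\notin D$ we have $f_if_i^\top\preceq M'\preceq M_{F[X]}$. Condition on $X'$ and apply (F1) to $\gamma M'+\sum_{i\in X''\setminus D}f_if_i^\top$. Whp,
$$\rho'\sum_{i\notin D}f_if_i^\top\preceq2\gamma M'+2F[X'']^\top F[X'']\preceq2(\gamma+1)M_{F[X]}.\qquad∎$$

### 3.2 Finding the rows to delete

The set $D$ is used only in the analysis. The algorithm finds a substitute by spectral filtering, an idea from robust statistics [DKKLMS, DHL].

**Lemma 3.** Let $F$ and $B$ have at most $N$ rows, columns and nonzeros, and norm $2^{O(\Lambda)}$. Suppose $B$ has a solver of cost $T$ and $(\beta,\rho)$-dominates all but at most $m$ rows of $F$. Assume that $\beta\ge1$ and the integer $m\ge 0$ are known. Then in $\tilde O(T+N)$ operations we can delete $O(\Lambda^2m)$ rows so that, whp, $B$ $(64\beta,\rho)$-dominates the rest.

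*Proof.* Call the dominated rows good, and let $Z$ be the matrix applied by the solver. We have $ZM_BZ\approx_4M_B^{-1}$. So (F2), applied to $FZ\,[\,I\ \ B^\top]$, estimates every $f_i^\top M_B^{-1}f_i$ within a factor 8. Delete the rows whose estimate exceeds $8\beta$. None of them is good, so there are at most $m$. The survivors satisfy $f_if_i^\top\preceq64\beta M_B$.

Let $q=2\Lambda$, and repeat the following round. Put $\Gamma=FZF^\top$, where $F$ now consists of the surviving rows. Use (F2) to estimate the scores $x_i=(\Gamma^q)_{ii}=\|\Gamma^\Lambda e_i\|^2$ within a factor 2. Delete the $m$ rows with the largest estimates, or all rows if fewer than $m$ remain.

To analyze a round, let $P$ be the coordinate projection onto the surviving good rows. Then $\|\Gamma^{1/2}P\Gamma^{1/2}\|=\|P\Gamma P\|\le2\beta/\rho$. Among all ways to delete at most $m$ rows, ours minimizes the sum of the remaining estimates. With $\varphi=(\operatorname{tr}\Gamma^q)^{1/q}$, this and Hölder's inequality give
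$$\sum_{i\text{ kept}}x_i\le4\operatorname{tr}(P\Gamma^q)\le\frac{8\beta}\rho\operatorname{tr}\Gamma^{q-1}\le\frac{8\beta}\rho N^{1/q}\varphi^{q-1}\le\frac{16\beta}\rho\varphi^{q-1}.$$

For a unit vector $u$ we have $(u^\top\Gamma u)^q\le u^\top\Gamma^qu$. Summing over an orthonormal eigenbasis of the kept principal submatrix gives $\varphi_{\rm new}^q\le\sum_{i\text{ kept}}x_i$. Therefore
$$\frac{\rho\,\varphi_{\rm new}}{16\beta}\le\Big(\frac{\rho\,\varphi}{16\beta}\Big)^{1-1/q}.$$
Initially $\varphi\le 2^{O(\Lambda)}$. After $O(\Lambda^2)$ rounds we have $\|\Gamma\|\le\varphi\le32\beta/\rho$, which gives $\rho F^\top F\preceq64\beta M_B$. Each round costs $\tilde O(T+N)$. ∎

### 3.3 The construction

The hypothesis of Theorem C stays true when $p$ decreases, so assume $1/2<p\le1$. The hypothesis also gives $\|A\|\le K^{1/p}$.

Let $\theta$ be a large power of $\Lambda$ and let $r\ge1$. Both are fixed below. Put
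$$\rho_j=\theta^{-j},\qquad r_j=r\,\theta^{j(1/p-1)},\qquad\text{so that}\quad(\rho_j/r_j)^p=\rho_j\,r^{-p}.\tag{2}$$
Let $J=O(\Lambda)$ be the least integer with $\rho_J^2N\le1/100$.

For $0\le j\le J$, draw a row set $X_j$ and a column set $Y_j$ by including each index with probability $\rho_j$, all independently. The sets $\hat X_j=\bigcup_{i\ge j}X_i$ and $\hat Y_j=\bigcup_{i\ge j}Y_i$ are then uniform samples of rate at most $2\rho_j$.

Initially all rows and columns are *alive*. Put $R_J=X_J$ and $C_J=Y_J$, and write $B_j=A[R_j,C_j]/r_j$. For $j=J,J-1,\dots,1$ perform two steps. Both use Lemma 3 with $\rho=\rho_j$, $\beta=O(\Lambda)$ and $m=\lfloor3200J\theta Kr^{-p}\rfloor$.

1. **Rows.** Apply Lemma 3 with $B=B_j$ to the alive rows of $A[\,:\,,C_j]/r_j$ that are outside $R_j$. The deleted rows are no longer alive. Let $R_{j-1}$ be $R_j$ together with the alive rows of $X_{j-1}$. Put $B_j'=A[R_{j-1},C_j]/r_j$.

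2. **Columns.** Apply Lemma 3 with $B=B_j'^\top$ to the alive columns of $A[R_{j-1},:\,]/r_j$ that are outside $C_j$. The deleted columns are no longer alive. Let $C_{j-1}$ be $C_j$ together with the alive columns of $Y_{j-1}$. Put $B_j''=A[R_{j-1},C_{j-1}]/r_j$.

Since $\rho_0=1$, the sets $R_0$ and $C_0$ consist of all alive rows and columns. The output is $A'=A[R_0,C_0]=rB_0$.

**The domination hypothesis of Lemma 3.** Let $L$ be the part of the SVD of $A$ with singular values larger than 1. Then $\|A-L\|\le1$, and $n_L(u)\le Ku^{-p}$ for all $u>0$. So for every $s>0$,
$$d(sL)=\int_0^\infty n_L(u/s)\frac{2u\,du}{(1+u^2)^2}\le Ks^p\,\frac{\pi p/2}{\sin(\pi p/2)}\le2Ks^p.\tag{3}$$

Consider step 1 of round $j$, and let $\mathcal R$ be the set of rows alive before it. This set is determined by the samples of index greater than $j$ and by the coins used in Lemma 3. Thus $X_j$ is independent of $(\mathcal R,\hat Y_j)$. Apply Lemma 2 to $L[\mathcal R,\hat Y_j]/r_j$ with the sample $X_j\cap\mathcal R$.

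The resulting Loewner inequalities remain true when we restrict the columns to $C_j\subseteq\hat Y_j$, even though $C_j$ may depend on $X_j$. They also remain true when we enlarge the sample to $R_j\supseteq X_j\cap\mathcal R$. Since $r_j\ge1$, (1) lets us replace $L$ by $A$ at the price of a constant factor in $\beta$. Hence whp $B_j$ $(O(\Lambda),\rho_j)$-dominates the alive rows outside a set $D$.

Step 2 is the same after transposition. The set $\mathcal C$ of columns alive before it does not depend on $Y_j$, and $R_{j-1}\subseteq\hat X_{j-1}$. So we apply Lemma 2 to $L[\hat X_{j-1},\mathcal C]^\top/r_j$ with the sample $Y_j\cap\mathcal C$.

In both steps, monotonicity of $d$, Jensen's inequality (once for rows and once for columns), (3) and (2) give
$$\mathbb E|D|\le\frac4{\rho_j}\,\mathbb E\,d\big(L[\hat X_{j-1},\hat Y_j]/r_j\big)\le\frac4{\rho_j}\,d\Big(\frac{2\sqrt\theta\,\rho_j}{r_j}L\Big)\le16\,\theta Kr^{-p}.$$
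By Markov's inequality, with probability at least $0.99$ all $2J$ sets $D$ have size at most $m$.

The total number of deletions is $O(J\Lambda^2m)=O(\Lambda^4\theta Kr^{-p})$. Take $r=(C\Lambda^4\theta/\varepsilon)^{1/p}$ with $C$ a large constant. Then there are at most $\varepsilon K$ deletions, and $r=\tilde O(\varepsilon^{-2})$.

**The solvers.** With probability at least $0.99$ we have $B_J=0$, and the identity is a solver for it.

Suppose we have a solver for $B_j$, so that step 1 can be run. After its deletions, $B_j$ $(64\beta,\rho_j)$-dominates all alive rows outside $R_j$. The algorithm has not yet used $X_{j-1}$, which has rate $\theta\rho_j$. Apply (F1) to the newly added rows together with the deterministic summand $64\beta\gamma M_{B_j}$. Whp,
$$M_{B_j}\preceq M_{B_j'}\preceq O(\Lambda^2\theta)\,M_{B_j}.$$
Lemma 1 now gives solvers for $B_j'$ and $B_j'^\top$, so step 2 can be run. The same argument gives
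$$M_{B_j'^\top}\preceq M_{B_j''^\top}\preceq O(\Lambda^2\theta)\,M_{B_j'^\top}.$$
Finally, $B_{j-1}=\theta^{1/p-1}B_j''$, so
$$M_{B_j''}\preceq M_{B_{j-1}}\preceq\theta^{2/p-2}M_{B_j''}.$$
Lemma 1 therefore gives a solver for $B_{j-1}$.

**The cost.** Let $N_j=\mathrm{nnz}(A[\hat X_j,\hat Y_j])$. The matrix $M_B$ acts as the identity on the zero columns of $B$. So the reductions from $B_{j-1}$ to $B_j$ can all be carried out on the nonzero rows and columns of $B_{j-1}$, and there are at most $N_{j-1}$ of each.

Let $T_j$ be the cost of the solver for $B_j$ with its zero rows and columns removed. Three uses of Lemma 1(c) and two uses of Lemma 1(b) give
$$T_{j-1}\le O(\Lambda^4)\,\theta^{1/p}\,(T_j+N_{j-1}+1).$$
Because $1/p<2$, we can fix $\theta=\Lambda^{O(1)}$ so that the factor in front is at most $\theta^2$.

We have $\mathbb EN_j\le4\theta^{-2j}N$. So with probability at least $0.99$, $\sum_j\theta^{2j}N_j\le400(J+1)N$. Also $\theta^{2J}\le100\,\theta^2N$. Unrolling the recurrence gives, for every $j$,
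$$T_j\le O(\theta^2)\sum_{i=0}^{J}\theta^{2i}(N_i+1)=\tilde O(N).$$

Restoring the zero rows and columns adds $O(N)$ per solve. Hence every call to Lemma 3 costs $\tilde O(N)$. A last use of Lemma 1(c) gives a solver for $A'=rB_0$ of cost $\tilde O(rN)=\tilde O(N\varepsilon^{-2})$. The failure probabilities add up to less than $0.1$. ∎

## 4. Proof of Theorem B

We count singular values by applying a step function to a resolvent, as in [MNSUW]. Here $\Lambda=\Theta(\log(N/\varepsilon))$. Let $S^*=\sum_i\sigma_i^p$, and suppose for now that we know a number $S\ge S^*$.

**Lemma 4.** Let $\varepsilon S/N\le t^p\le S$ and $K=S/t^p$. In $\tilde O(N\varepsilon^{-6})$ operations we can whp compute an integer $\nu$ with
$$n_A((1+\varepsilon)t)-8\varepsilon K\le\nu\le n_A(t).$$

*Proof.* We have $n_{A/t}(s)\le Ks^{-p}$ for all $s>0$. Apply Theorem C to $A/t$ to get $A'$. By interlacing,
$$n_A(ts)-\varepsilon K\le n_{A'}(s)\le n_A(ts)\qquad\text{for all } s>0 .$$

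Take $Z$ from Lemma 1(a) for $A'$, with $\eta=\varepsilon/8$, and put $W=I-Z$. The spectrum of $W$ lies in $[0,1]$. By Weyl's inequality, the $i$th largest eigenvalue of $W$ is at most $\frac12+\frac\varepsilon8$ if $\sigma_i(A')\le1$. It is at least $\frac12+\frac\varepsilon4$ if $\sigma_i(A')>1+\varepsilon$.

For $\ell=O(\Lambda/\varepsilon^2)$, define the polynomial
$$\psi(x)=\Pr\big[\mathrm{Bin}(\ell,x)\ge(\tfrac12+\tfrac{3\varepsilon}{16})\ell\big].$$
It has degree at most $\ell$ and maps $[0,1]$ into $[0,1]$. By Hoeffding's inequality, $\psi\le\varepsilon/N$ on $[0,\frac12+\frac\varepsilon8]$ and $\psi\ge1-\varepsilon/N$ on $[\frac12+\frac\varepsilon4,1]$. Hence
$$n_{A'}(1+\varepsilon)-2\varepsilon\le\|\psi(W)\|_F^2\le n_{A'}(1)+\varepsilon\le2K.$$

Use (F2) to estimate $\|\psi(W)\|_F^2$ within a factor $1\pm\varepsilon$. This takes $\tilde O(\varepsilon^{-4})$ solves. The estimate $\tilde n$ satisfies
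$$n_A((1+\varepsilon)t)-5\varepsilon K\le\tilde n\le n_A(t)+3\varepsilon K.$$
Repeat the whole procedure $O(\Lambda)$ times, stopping any run that exceeds its time bound, and let $\tilde n$ be the median. The inequalities then hold whp. Output $\nu=\lceil\tilde n-3\varepsilon K\rceil$. ∎

Let $t_l=t_0(1+\varepsilon)^l$, where $t_0^p=\varepsilon S/N$. For each of the $O(\Lambda/\varepsilon)$ indices $l\ge0$ with $t_l^p\le S$, let $\nu_l$ be the output of Lemma 4 at $t_l$. Define
$$\tilde\sigma_i=\max\{t_l:\nu_l\ge i\},$$
with $\tilde\sigma_i=0$ if the set is empty. Since $\nu_l\le n_A(t_l)$, we have $\tilde\sigma_i\le\sigma_i$.

Put $w_0=t_0^p$, and $w_l=t_l^p-t_{l-1}^p$ for $l\ge1$. Then
$$\sum_i\tilde\sigma_i^p\ge\sum_lw_l\nu_l\ge\sum_lw_l\,n_A(t_{l+1})-8\varepsilon S\sum_l\frac{w_l}{t_l^p}.$$
Each $\sigma_i$ contributes at least $(1+\varepsilon)^{-2p}\sigma_i^p-t_0^p$ to the first sum on the right. The last sum is at most $1+\ln(N/\varepsilon)$. Therefore
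$$\sum_i\tilde\sigma_i^p\ge S^*-O(\varepsilon\Lambda)\,S.$$
Run this with $\varepsilon$ reduced by a factor $O(\Lambda)$, so that the error is at most $\varepsilon S/4$.

It remains to choose $S$. Start from $S=N\|A\|_F^p$, which lies between $S^*$ and $N^{1+p/2}S^*$. If $\sum\tilde\sigma_i^p<S/4$, then $S^*\le S/2$, so we halve $S$ and repeat. After $O(\Lambda)$ halvings we stop with $S\le4S^*$, and the error is at most $\varepsilon S^*$. The total cost is $\tilde O(N\varepsilon^{-7})$. ∎

## 5. Proof of Theorem A

In this section $\Lambda=\Theta(\log(N+\|A\|))$.

**Proposition 5.** Fix $\delta\in(0,1/2]$. Suppose $\sigma_{k+1}(A)\le1$ and $1\le k,\lambda\le N$. Whp we can construct a solver for $A$ of cost
$$T^*=\tilde O(N+k^2\lambda^{1/2+\delta}),$$
using $\tilde O(T^*+k^\omega+kN/\lambda^2)$ operations.

*Proof of Theorem A from Proposition 5.* If $\kappa>k$, conjugate gradient on the normal equations needs $k+O(\kappa\log(2/\varepsilon))$ iterations [AL]. This costs $\tilde O(N\kappa)$.

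Otherwise, scale so that $\sigma_+=1$. Apply Proposition 5 with $\lambda=\sqrt{k/\kappa}$ and with $2\delta$ in place of $\delta$. Then $kN/\lambda^2=N\kappa$. We have $A^\top A\preceq M_A\preceq(1+\kappa^2)A^\top A$. So (F4) solves the normal equations to the required accuracy with $O(\kappa\log(2/\varepsilon))$ solves. The claim follows because
$$\kappa T^*=\tilde O\big(N\kappa+k^{9/4+\delta}\kappa^{3/4-\delta}\big).$$

Now let $A\succ0$. Then $M_A\approx_2(I+A)^2$. By (F4), $O(\Lambda)$ solves apply a matrix $Z$ within $\frac12(1+\|A\|)^{-2}$ of $(I+A)^{-2}$ in norm. The symmetric part of $(I+A)Z$ is then $\approx_2(I+A)^{-1}$. Since $A\preceq I+A\preceq(1+\kappa)A$, we need only $\tilde O(\sqrt\kappa)$ solves. Conjugate gradient on $A$ itself needs $k+\tilde O(\sqrt\kappa)$ iterations. So both cases go through with $\sqrt\kappa$ in place of $\kappa$. Passing between error norms costs a logarithm of the condition number. ∎

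The rest of this section proves Proposition 5.

### Step 0: a provisional solver

We treat the matrices $A/2^i$ for decreasing $i$, as in [KLMMS]. Each satisfies the hypothesis. When $2^i\ge\|A\|_F$, the identity is a solver, so there are $O(\Lambda)$ stages.

By Lemma 1(c), a solver for $A/2$ of cost $T^*$ gives a *provisional* solver for $A$ of cost $O(T^*)$. We use it only to compute sampling probabilities. The solver built below never calls it, so the cost does not grow from stage to stage.

### Step 1: scores

Let $Q=(I-M_A^{-1})^\Lambda$ and $Q'=(I-M_{A^\top}^{-1})^\Lambda$. They act on right and left singular vectors, respectively, by the factor $g(\sigma)=(\sigma^2/(1+\sigma^2))^\Lambda$. This function satisfies
$$g(\sigma)\le2^{-\Lambda}\ \ (\sigma\le1),\qquad g(\sigma)\ge1/e\ \ (\sigma^2\ge\Lambda),\qquad\sigma(1-g(\sigma))\le\sqrt\Lambda .$$
In particular, $\|Q\|_F^2$ and $\|Q'\|_F^2$ are at most $k+1$. By Lemma 1, at cost $\tilde O(T^*)$ we can apply symmetric matrices $\tilde Q$ and $\tilde Q'$ that are within $1/(N+\|A\|)$ of $Q$ and $Q'$ in norm.

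Let the columns of $V$ be the right singular vectors of $A$ with $\sigma^2>\Lambda$. For each column index $c$,
$$\|V^\top e_c\|\le e\|Qe_c\|\le e\big(\|\tilde Qe_c\|+1/N\big).$$
So (F2) gives numbers $\ell_c\ge\|V^\top e_c\|^2$ with $\sum_c\ell_c=O(k)$.

Put $E=(I-\tilde Q')A$, so that $\|E\|\le\sqrt\Lambda+1$. Let $x$ be supported on a column set $C$. From $Ax=\tilde Q'Ax+Ex$ and Cauchy–Schwarz,
$$(Ax)_i^2\le\big(\|\tilde Q'e_i\|^2+\|E[i,C]\|^2\big)\;x^\top M_Ax.\tag{4}$$

### Step 2: sampling

Let $\theta$ be a large power of $\Lambda$, let $\rho_j=\theta^{-j}$, and let $J\ge0$ be the least integer with $\theta^J\ge\lambda$.

**Columns.** Give each column an independent uniform label $u_c\in[0,1]$. Put $\pi_c=\min(1,\gamma\ell_c)$ and
$$H=\{c:u_c\le\pi_c\},\qquad U_j=\{c:u_c\le\rho_j\},\qquad C_j=H\cup U_j .$$
The columns in $H$ are *heavy*. Let $D_j$ be the diagonal matrix with entry $1/\max(\pi_c,\rho_j)$ for $c\in C_j$, and 0 elsewhere. By (F1), whp
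$$V^\top D_jV\approx_2I\qquad(0\le j\le J).\tag{5}$$

**Rows.** By (F2), compute numbers $a_i$ and $b_{ij}$ that lie between one and four times, respectively,
$$\|\tilde Q'e_i\|^2+\|E[i,H]\|^2\qquad\text{and}\qquad\|E[i,U_j]\|^2 .$$
Give each row an independent uniform label $v_i\in[0,1]$, and put $p_{ij}=\min(1,2\gamma\max(a_i,b_{ij}))$. Let $B_j$ consist of the rows $A[i,C_j]/\sqrt{p_{ij}}$ with $v_i\le p_{ij}$. By (4) and (F1), whp
$$M_{B_j}\approx_2M_{A[:,C_j]}\qquad(0\le j\le J).\tag{6}$$
The rows in $H'=\{i:v_i\le2\gamma a_i\}$ are *heavy*. Rows and columns that are not heavy are *light*.

### Step 3: counting nonzeros

We have $\mathbb E|H|=\tilde O(k)$. Since $\sum_ia_i\le4\|\tilde Q'\|_F^2+4\|E\|^2|H|$, we also have $\mathbb E|H'|=\tilde O(k)$.

Every light row of $B_j$ belongs to
$$I_j=\{i:v_i\le8\gamma\|E[i,U_j]\|^2\},$$
and $\Pr[i\in I_j]\le8\gamma\rho_j\|E\|^2$. So the expected number of nonzeros of $A$ that lie in a row of $I_j$ or a column of $U_j$ is $\tilde O(\rho_jN)$. This number also bounds $|I_j|$ and $|U_j|$, because $A$ has no zero rows or columns. All other nonzeros of $B_j$ lie in $H'\times H$.

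At the last level we need a finer count. Consider the block of $B_J$ formed by its light rows and light columns. Let $B^{\rm fat}$ consist of the rows of this block with at least two nonzeros.

Let $\deg_i$ be the number of nonzeros of $A[i,U_J]$. For every column $c$,
$$\deg_i\cdot\mathbf 1[\deg_i\ge2]\le2\,\#\{c'\in U_J\setminus\{c\}:A_{ic'}\ne0\}.$$
The right side is independent of the event $c\in U_J$. Given $U_J$, the probability that $i\in I_J$ is at most $8\gamma\sum_{c\in U_J}E_{ic}^2$. Hence
$$\mathbb E\sum_{i\in I_J}\deg_i\cdot\mathbf 1[\deg_i\ge2]\le16\gamma\rho_J^2\sum_i\|E[i,:]\|^2\,\mathrm{nnz}(A[i,:])=\tilde O(N/\lambda^2).$$
The sum on the left bounds $\mathrm{nnz}(B^{\rm fat})$.

By Markov's inequality, with probability at least $1/2$ we have, for all $j$,
$$|H|+|H'|=\tilde O(k),\qquad|B_j|=\tilde O(k^2+\rho_jN),\qquad\mathrm{nnz}(B^{\rm fat})=\tilde O(N/\lambda^2).\tag{7}$$
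These bounds can be checked, so we repeat Step 2 until they hold. Whp this takes $O(\Lambda)$ trials, and (5) and (6) hold in every trial. The total cost is $\tilde O(T^*)$.

### Step 4: from level $j+1$ to level $j$

Let $\Delta=C_j\setminus C_{j+1}$. Split $B_j$ into $B'=B_j[:,C_{j+1}]$ and $B''=B_j[:,\Delta]$.

Every $c\in\Delta$ has $\pi_c<u_c\le\rho_j$, so $D_j$ equals $1/\rho_j$ on $\Delta$. For $x$ supported on $\Delta$, (5) therefore gives $\|V^\top x\|^2\le2\rho_j\|x\|^2$. Define
$$y=D_{j+1}V(V^\top D_{j+1}V)^{-1}V^\top x,$$
with $y=0$ if $V$ has no columns. Then $y$ is supported on $C_{j+1}$, and $V^\top y=V^\top x$. Since $D_{j+1}^2\preceq D_{j+1}/\rho_{j+1}$, (5) gives $\|y\|^2\le4\theta\|x\|^2$.

The vector $w=x-y$ is supported on $C_j$ and is orthogonal to $V$. So $\|Aw\|^2\le\Lambda\|w\|^2$, and by (6),
$$\|B_jw\|^2\le2(1+\Lambda)\|w\|^2=O(\Lambda\theta)\|x\|^2.$$
Now $B''x=B'y+B_jw$, and $y$ and $w$ are linear in $x$. Thus $B''=B'Y_1+Y_2$ with $\|Y_1\|^2\le4\theta$ and $\|Y_2\|^2=O(\Lambda\theta)$. It follows that
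$$M_{B'^\top}\preceq M_{B_j^\top}\preceq O(\Lambda\theta)\,M_{B'^\top}.$$

Also, $M_{B'}$ is a principal submatrix of $M_{B_j}$, so (6) gives $M_{B'}\approx_4M_{B_{j+1}}$. Lemma 1 therefore passes a solver along
$$B_{j+1}\to B'\to B'^\top\to B_j^\top\to B_j .$$
If $T_j$ is the cost of the solver for $B_j$, then
$$T_j\le O(\Lambda^3)\sqrt\theta\,(T_{j+1}+|B_j|)\le\theta^{1/2+\delta}(T_{j+1}+|B_j|),\tag{8}$$
where we fix $\theta=\Lambda^{O(1/\delta)}$ large enough for the second inequality.

### Step 5: the last level

Let $B=B_J$. We build a solver for $B$ of cost $\tilde O(k^2+\rho_JN)$, using $\tilde O(N+k^\omega+kN/\lambda^2)$ operations.

**Splitting $B$.** By (6), $\sigma_{k+1}(B)\le2$. The same bound holds for every submatrix of $B$.

In the light block, the rows outside $B^{\rm fat}$ have at most one nonzero each. The submatrix they form has orthogonal columns, so at most $k$ of its columns have norm greater than 2. Let $B^{\rm low}$ consist of these columns of the submatrix, together with all entries of $B$ in a heavy row or a heavy column. After padding with zeros,
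$$B=B^{\rm low}+B^{\rm fat}+B^{\rm small},\qquad\operatorname{rank}B^{\rm low}=\tilde O(k),\qquad\|B^{\rm small}\|\le2 .$$

**Compressing $B^{\rm fat}$.** We use the randomized power method [HMT], without storing its basis. Work on the nonzero rows and columns of $B^{\rm fat}$. Let $W=\frac14(B^{\rm fat})^\top B^{\rm fat}$, which has at most $k$ eigenvalues above 1. Draw $\Omega_0$ from (F3) with $r=k$, and put
$$Y=W^\Lambda\Omega_0^\top,\qquad P=Y(I+Y^\top Y)^{-1}Y^\top=I-(I+YY^\top)^{-1}.$$

We claim that $\|B^{\rm fat}(I-P)\|\le3$ whp. Let $x=(I-P)z$ with $\|z\|=1$. Then $\|x\|\le1$ and $\|\Omega_0W^\Lambda x\|=\|Y^\top x\|\le\frac12$.

Write $W^\Lambda x=u+u'$, where $u$ is the component in the span of the eigenvectors with eigenvalue above 1. Then $\|u'\|\le1$. Since $\|\Omega_0\|\le\sqrt N$, (F3) gives
$$\|u\|\le\sqrt2\,\|\Omega_0u\|\le\sqrt2\,\big(\tfrac12+\sqrt N\big).$$
So $\|W^\Lambda x\|\le4\sqrt N$. By Jensen's inequality, $(x^\top Wx)^{2\Lambda}\le x^\top W^{2\Lambda}x\le16N\le2^{2\Lambda}$. Hence $x^\top Wx\le2$, which proves the claim.

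The matrix $\hat B=B^{\rm low}+B^{\rm fat}P$ therefore has rank $\tilde O(k)$ and satisfies $\|B-\hat B\|\le5$.

**Solving with $\hat B$.** Draw embeddings $\Omega_1$ and $\Omega_2$ from (F3) for the column space and the row space of $\hat B$. Form the $\tilde O(k)\times\tilde O(k)$ matrix
$$G=\Omega_1\hat B\Omega_2^\top=\Omega_1B^{\rm low}\Omega_2^\top+(\Omega_1B^{\rm fat}Y)(I+Y^\top Y)^{-1}(\Omega_2Y)^\top .$$
The cost has three parts.

* The first term costs $\tilde O(|B|+k^2)$.
* We compute $Y^\top Y$, $\Omega_1B^{\rm fat}Y$ and $\Omega_2Y$ one column at a time. Each column costs $\tilde O(k+\mathrm{nnz}(B^{\rm fat}))$. By (7), the total is $\tilde O(k^2+kN/\lambda^2)$.
* The remaining products, and the inverses of the positive definite matrices $I+Y^\top Y$ and $I+GG^\top$, cost $\tilde O(k^\omega)$.

We now have a solver for $G^\top$ of cost $\tilde O(k^2)$, and we can multiply by $\hat B$ or $\hat B^\top$ at cost $\tilde O(|B|+k^2)$. By (F3) and (1), whp
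$$M_{G^\top}\approx_2M_{(\Omega_1\hat B)^\top},\qquad M_{\Omega_1\hat B}\approx_2M_{\hat B}\approx_{51}M_B .$$
Lemma 1 gives a solver for $B$ of cost $T_J=\tilde O(k^2+\rho_JN)$.

### Step 6: the total

Unroll (8), using (7), $\frac12+\delta\le1$ and $\theta^J\le\theta\lambda$. This gives
$$T_0\le\sum_{j=0}^J\theta^{(j+1)(1/2+\delta)}\,\tilde O(k^2+\theta^{-j}N)=\tilde O(N+k^2\lambda^{1/2+\delta}).$$
The set $C_0$ contains every column, so $M_{B_0}\approx_2M_A$ by (6). Lemma 1(c) gives the required solver for $A$. This proves Proposition 5, and with it Theorem A. ∎

## 6. What remains open

Theorem A does not give all of Problem 2.5 when $\omega<3$. For $\omega>9/4$, the missing instances all have $N<k^\omega$ and $k^{\Omega(1)}\le\kappa<k$. For these, the third term of our bound can dominate.

Theorem B stops at $p>1/2$, the same threshold as the dense result of [DS].

The logarithmic factors in both theorems are large, and we have not analyzed finite precision.

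## References

* [A+] N. Amsel et al. Linear systems and eigenvalue problems: open questions from a Simons workshop. arXiv:2602.05394, version updated August 2026.
* [AL] O. Axelsson, G. Lindskog. On the rate of convergence of the preconditioned conjugate gradient method. Numer. Math. 48, 1986.
* [CLMMPS] M. Cohen, Y. T. Lee, C. Musco, C. Musco, R. Peng, A. Sidford. Uniform sampling for matrix approximation. ITCS 2015.
* [Co] M. Cohen. Nearly tight oblivious subspace embeddings by trace inequalities. SODA 2016.
* [DHL] Y. Dong, S. Hopkins, J. Li. Quantum entropy scoring for fast robust mean estimation and improved outlier detection. NeurIPS 2019.
* [DKKLMS] I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, A. Stewart. Robust estimators in high dimensions without the computational intractability. FOCS 2016.
* [DMY] M. Dereziński, C. Musco, J. Yang. Faster linear systems and matrix norm approximation via multi-level sketched preconditioning. arXiv:2405.05865.
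* [DR] M. Dereziński, E. Rebrova. Sharp analysis of sketch-and-project methods via a connection to randomized singular value decomposition. arXiv:2208.09585.
* [DS] M. Dereziński, A. Sidford. Approaching optimality for solving dense linear systems with low-rank structure. arXiv:2507.11724.
* [DY] M. Dereziński, J. Yang. Solving dense linear systems faster than via preconditioning. arXiv:2312.08893.
* [HMT] N. Halko, P.-G. Martinsson, J. Tropp. Finding structure with randomness. SIAM Review 53, 2011.
* [KLMMS] M. Kapralov, Y. T. Lee, C. Musco, C. Musco, A. Sidford. Single pass spectral sparsification in dynamic streams. FOCS 2014.
* [MNSUW] C. Musco, P. Netrapalli, A. Sidford, S. Ubaru, D. Woodruff. Spectrum approximation beyond fast matrix multiplication: algorithms and hardness. arXiv:1704.04163.
* [NN] J. Nelson, H. Nguyen. OSNAP: faster numerical linear algebra algorithms via sparser subspace embeddings. FOCS 2013.
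* [OAI] OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026. See also the exposition by B. Li, arXiv:2611.04175.
* [Tr] J. Tropp. User-friendly tail bounds for sums of random matrices. Found. Comput. Math. 12, 2012.
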